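\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\Sg}{\mathfrak S}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{Computing in arithmetic groups in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a presentation of $\GG(\ZZ)$, for any reductive $\QQ$-subgroup $\GG$ of a fixed $\GL_N$, in time linear in the covolume up to a factor polynomial in the length of the input. This dependence on the covolume is optimal. Afterwards, any element of the group can be written in the generators in polynomial time. Unit groups of orders in semisimple algebras are a special case.
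\end{abstract}

\section{Introduction}

Let $\Lambda$ be an order in a semisimple algebra over $\QQ$. Braun, Coulangeon, Nebe and Sch\"onnenbeck used Vorono\"{\i}'s algorithm and Bass--Serre theory to compute a presentation of $\Lambda^\times$ and to write a given unit as a word in the generators \cite[Theorems 4.1 and 5.2]{BCNS}. Neither algorithm comes with a bound on its running time. The second crosses Vorono\"{\i} domains one by one, and takes exponential time already for unipotent elements of $\GL_2(\ZZ)$.

We treat both problems for the group $\Gamma=\GG(\ZZ)$ of integer points of any reductive $\QQ$-group $\GG\subset\GL_N$. The group is given as the stabilizer of an integral tensor of fixed format, such as a quadratic form or the tuple of right multiplications by a basis of $\Lambda$. Let $s$ be the number of bits of this tensor, $X$ the symmetric space, and $V$ the volume of $\Gamma\backslash X$ (a split central torus is first removed). We prove that a presentation of $\Gamma$ can be computed deterministically in
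\begin{equation}\label{bound}
V\cdot s^{O(1)}
\end{equation}
bit operations (Theorem \ref{main}). After this computation, a matrix $\gamma\in\Gamma$ with $s'$ bits can be written as a product of powers of the generators in $(s+s')^{O(1)}$ bit operations, however large $V$ is (Theorem \ref{word}). The group may have torsion and need not be cocompact. The exponent of $V$ in \eqref{bound} cannot be lowered, even for orders in $\QQ^{2\times2}$. The implied constants depend on $N$ and on the format of the tensor.

The method replaces Vorono\"{\i} domains by open sets attached to flags of sublattices. These have unipotent stabilizers, and every ball of a fixed small radius lies in one of them, which is why words are short. Their $\Gamma$-orbits have short canonical labels, so that isometry testing becomes a dictionary search. The main work is to count these orbits (Theorem \ref{covering}) and to enumerate them, although one set may meet infinitely many others (Lemma \ref{search}).

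General algorithms for arithmetic groups, without complexity bounds, are due to Grunewald and Segal \cite{GS}. For Fuchsian and Kleinian groups there are practical algorithms of Voight, Page and Rickards \cite{Voi,Pag,Ric}. The fastest take time about $V^2$, heuristically or experimentally. Ba\"{\i}t and Page \cite{BP} recently obtained presentations and cohomology of cocompact Fuchsian groups in quasi-linear time, but they start from a fundamental polygon, for which they quote the heuristic bound $O(V^2)$. Lipnowski and Page have announced an algorithm for compact congruence manifolds \cite{LP}, whose running time is, to our knowledge, quadratic in $V$. For compact manifolds we also obtain the whole homotopy type within the bound \eqref{bound} (Theorem \ref{compact}). For number fields, a bound essentially linear in the regulator goes back to Buchmann \cite{Buc}.

Several ingredients are classical. The use of flags in reduction theory follows Grayson and Lenstra \cite{Gra,Len}. Lemma \ref{height} is an effective form of an argument of Borel and Harish-Chandra \cite{BHC}; compare Daw and Orr \cite{DO}. Leaving the thin part by expanding short unipotent elements is an idea of Kazhdan and Margulis, and Gelander \cite{Gel} used deformations of this kind to bound homotopy types linearly in the volume.

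Section 2 sets up the reduction theory. In Section 3 we construct a complex on which $\Gamma$ acts and bound the size of the quotient. Section 4 computes the presentation and Section 5 solves the word problem. Section 6 contains examples and the lower bound, and Section 7 discusses the form of the output.

\section{Preliminaries}

\subsection{Groups}

Fix $N$ and a representation $\rho:\GL_N\to\GL_M$ which is a direct sum of tensor products of copies of the standard representation and its dual, in the standard bases. Thus $\rho$ commutes with transposition, preserves diagonal matrices and maps $\GL_N(\ZZ)$ into $\GL_M(\ZZ)$. Constants implied by $O$, $\ll$ and $\asymp$ depend only on $N$ and $\rho$. Time means bit operations on a random access machine.

The input is a vector $t\in\ZZ^M$ with $s\ge2$ bits, whose stabilizer $\GG\subset\GL_N$ is reductive, though not necessarily connected. Every reductive $\QQ$-subgroup arises in this way for some $\rho$ \cite[Proposition 3.1]{Del}. Put $G=\GG(\RR)$ and $\Gamma=G\cap\GL_N(\ZZ)$. Let $\g$ be the Lie algebra of $G$ and $\g_\ZZ=\g\cap\ZZ^{N\times N}$. We assume that $\GG^0$ has no nontrivial $\QQ$-character, so that $\Gamma$ has finite covolume \cite{BHC}.

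\begin{rem}\label{char}
The last assumption can be arranged in polynomial time without changing $\Gamma$. Compute the primitive idempotents $e_i$ of the commutative semisimple $\QQ$-algebra generated by $1$ and the centre of $\g_\ZZ$; this requires only factoring polynomials over $\QQ$ \cite{LLL}. Let $\omega_i$ generate the top exterior power of $\ZZ^N\cap e_i\QQ^N$, and append $\sum_i\omega_i\otimes\omega_i\in\bigoplus_{m\le N}(\ZZ^N)^{\otimes2m}$ to $t$. As $\Gamma$ permutes the $e_i$, it fixes this tensor. The new stabilizer contains the derived group of $\GG^0$, so it is reductive. A split central torus of its identity component acts on each $e_i\QQ^N$ by scalars of determinant one, so it is trivial.
\end{rem}

Call a set \emph{tame of size $S$} if it is defined by a first order formula over $\RR$ of bounded length, involving polynomials of bounded degree whose coefficients lie in a real number field of bounded degree, all written with $S$ bits. We use real algebraic geometry in fixed dimension in the following form \cite[Chapters 11, 14 and 16]{BPR}.

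\begin{quote}
(RA) A tame set of size $S$ has $O(1)$ connected components. In time $S^{O(1)}$ one can compute a tame description of each component, and a point of each with coordinates in a real number field of bounded degree.
\end{quote}

\subsection{Forms}

Let $\PP$ be the cone of positive definite real symmetric $N\times N$ matrices. Write $x[g]=g^Txg$ and $g\cdot x=x[g^{-1}]$. The invariant distance is $d(x,y)=(\sum\log^2\lambda_i)^{1/2}$, where the $\lambda_i$ are the eigenvalues of $x^{-1}y$. It comes from a complete metric of nonpositive curvature, with geodesics $r\mapsto x(x^{-1}y)^r$. Closed balls are written $B(x,r)$. The Euclidean norm $|w|_x=\tr(x^{-1}w^Txw)^{1/2}$ on $\RR^{N\times N}$ is submultiplicative, and
\begin{equation}\label{norm}
|gwg^{-1}|_{g\cdot x}=|w|_x,\qquad |w|_y\le e^{d(x,y)}|w|_x .
\end{equation}

By Mostow's theorem \cite{Mos} there is $x_0\in\PP$ with $x_0^{-1}G^Tx_0=G$. This is a tame condition, so we can compute such an $x_0$ in time $s^{O(1)}$. Put $t^*=\rho(x_0)t$ and
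\[
X=\{x\in\PP\mid x_0^{-1}x\in G\}=\{x\in\PP\mid\rho(x)t=t^*\}.
\]
This set is $G$-invariant. For $x,y\in X$ the element $x^{-1}y\in G$ is diagonalizable with positive eigenvalues, so all its real powers lie in $G$. Hence $X$ is totally geodesic and equals $G^0\cdot x_0$. It is the symmetric space of $G$, with the metric given by the trace form. We put $V=\vol(\Gamma\backslash X)$, and $V=1$ if $X$ is a point.

A \emph{basis} is an element $b\in\GL_N(\ZZ)$. Put $t_b=\rho(b)^{-1}t$ and $t_b^*=\rho(b)^Tt^*$. Then $t_b=t_{b'}$ if and only if $\Gamma b=\Gamma b'$. In that case $t^*_b=t^*_{b'}$ too, because $G^T$ fixes $t^*$. Moreover
\begin{equation}\label{local}
X[b]=\{y\in\PP\mid\rho(y)t_b=t_b^*\},\qquad t_{bc}=\rho(c)^{-1}t_b,\qquad t^*_{bc}=\rho(c)^Tt_b^* .
\end{equation}
So we can work in the basis $b$ knowing only the pair $(t_b,t_b^*)$.

\subsection{Reduced forms and frames}

Write $y\in\PP$ as $n^Tan$, with $n$ upper unitriangular and $a=\diag(a_1,\dots,a_N)$, and put $q_i=a_{i+1}/a_i$. Let $\Sg$ be the Siegel set defined by $q_i>1/3$ and $|n_{ij}|<1$ for $i<j$. On $\Sg$ the matrices $n$, $a^{1/2}na^{-1/2}$, $ana^{-1}$ and their inverses are bounded. Thus $y\asymp a$ as quadratic forms, and $a_i$ is comparable to the $i$th successive minimum of the form $y$.

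Consequently there is a constant $K\ge1$ with the following property. If $y,y'\in\Sg$, $c\in\GL_N(\ZZ)$ and $d(y[c],y')\le2$, then
\begin{equation}\label{siegel}
K^{-1}\le q_i/q_i'\le K,\qquad c_{ij}^2\le Ka_j/a_i .
\end{equation}
Indeed $a_i\asymp a_i'$, and evaluating $y$ on the $j$th column of $c$ gives $\sum_ia_ic_{ij}^2\ll a'_j$. Fix an integer $K$ with this property, and put $\kappa=3^NK$ and $R=(2\kappa)^N$.

A set $I\subset\{1,\dots,N-1\}$ divides $\{1,\dots,N\}$ into \emph{blocks}, by cutting after each $i\in I$. Let $U_I$ be the group of block upper triangular matrices with identity diagonal blocks. Then $U_I\subset U_J$ for $I\subset J$. Let $\Sigma_I$ be the finite set of block diagonal $l\in\GL_N(\ZZ)$ such that $l$ or $l^{-1}$ has all entries at most $(KR^N)^{1/2}$ in absolute value. Its elements normalize $U_I(\ZZ)$.

\begin{defn}
Put $m_I=\max(\{1\}\cup\{q_j\mid j\notin I\})$. A form has \emph{type $I$} if all $q_i>1/3$, if $m_I<R$, and if $q_i>\kappa m_I$ for $i\in I$. Let $O_I$ be the set of forms of type $I$ with $|n_{ij}|<1$ whenever $i<j$ lie in the same block. A \emph{frame} $\sigma=(b,I)$ of type $I$ is a coset $bU_I(\ZZ)$ in $\GL_N(\ZZ)$. Its \emph{domain} is the open set $D_\sigma=\{x\in\PP\mid x[b]\in O_I\}$. The frame is \emph{active} if $D_\sigma$ meets $X$.
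\end{defn}

Replacing $y$ by $y[u]$ with $u\in U_I(\RR)$ changes neither $a$ nor the diagonal blocks of $n$, so $D_\sigma$ is well defined. By the usual size reduction, a suitable $u\in U_I(\ZZ)$ makes all entries of $n$ outside the diagonal blocks at most $1/2$ in absolute value.

\begin{lemma}\label{frames}
\begin{enumerate}
\item If $x\in D_\sigma$, then $\sigma$ contains a basis $b$ with $x[b]\in\Sg$.
\item If $x\in D_{(b,I)}$, $d(x,x')\le2$ and $x'[b']\in\Sg$, then $b'\in b\Sigma_IU_I(\ZZ)$.
\item If the domains of two frames meet, then one type contains the other.
\item A ball of radius $1$ meets $O(1)$ domains. If its centre is rational, a list of $O(1)$ frames including all of these can be computed in polynomial time.
\item There is a constant $\delta>0$ such that, for rational $z\in\PP$, a frame whose domain contains $B(z,\delta)$ can be computed in polynomial time. In particular, every ball of radius $\delta/2$ lies in a domain.
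\end{enumerate}
\end{lemma}

\begin{proof}
Size reduction gives (1).

For (2) we may assume $x[b]\in\Sg$, and we apply \eqref{siegel} to $c=b^{-1}b'$. If $j\le k<i$ with $k\in I$, then $a_i/a_j>3^{-N}\kappa=K$, so $c_{ij}=0$. If $i,j$ lie in the same block, then $c_{ij}^2\le KR^N$. Hence $c\in\Sigma_IU_I(\ZZ)$.

For (3), choose bases as in (1) at a common point. If there were $i\in I\setminus J$ and $j\in J\setminus I$, then $q_i>\kappa q_j$ and $q_j'>\kappa q_i'$. By \eqref{siegel} this would give $\kappa<K$, which is false.

For (4), let $b'$ be an LLL-reduced basis for the centre \cite{LLL}. By (2), each frame in question is $(b'l,I)$ for some $I$ and $l\in\Sigma_I$.

For (5), let $b$ be LLL-reduced for $z$, so that $y=z[b]$ has $q_i\ge1/2$ and $|n_{ij}|\le1/2$. One of the $N$ intervals $((2\kappa)^k,(2\kappa)^{k+1}]$, $0\le k<N$, contains no $q_i$. Put $I=\{i\mid q_i>(2\kappa)^{k+1}\}$. Then $m_I\le R/2$, and $q_i>2\kappa m_I$ for $i\in I$. Consider the forms induced by $y$ on the successive quotients of the flag defined by $I$. Up to scaling they lie in a fixed compact set, and they determine the diagonal blocks of $n$ continuously. Moving $y$ by at most $\delta$ changes these forms, and each $a_i$, by a factor at most $e^\delta$. So $B(y,\delta)\subset O_I$ for a small constant $\delta$.
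\end{proof}

\subsection{Normal bases}

Ordering the matrix entries by superdiagonals gives a central series $Z_1\supset\dots\supset Z_{m+1}=1$ of the integral upper unitriangular group, with infinite cyclic quotients. A \emph{Mal'cev sequence} of a subgroup $\Delta$ is a sequence $u_1,\dots,u_m$ in $\Delta$ such that $u_k$ generates $\Delta\cap Z_k$ modulo $Z_{k+1}$, with $u_k=1$ if this quotient is trivial. Ignoring the trivial $u_k$, every element of $\Delta$ is uniquely a product $u_1^{e_1}\cdots u_m^{e_m}$. The exponents are found in polynomial time by successive division, since the entries of $u_k^e$ are polynomials in $e$. These expressions for the commutators $[u_i,u_j]$ give a presentation of $\Delta$. The next lemma is of a standard kind; compare \cite{GS,MMNV}.

\begin{lemma}\label{unip}
Every $U_I(\ZZ)$-orbit in $\ZZ^M$ has a canonical element with the following property. From any $\tau$ in the orbit one can compute in polynomial time the canonical element, a matrix in $U_I(\ZZ)$ carrying $\tau$ to it, and a Mal'cev sequence of its stabilizer.
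\end{lemma}

\begin{proof}
Order the coordinates so that $\rho(U_I)$ is lower unitriangular. Suppose that the first $j$ coordinates of $\tau$ have been made canonical, and that we have a Mal'cev sequence $(u_k)$ of the subgroup $\Delta_j$ preserving them. The map $\phi(u)=(\rho(u)\tau-\tau)_{j+1}$ is a homomorphism $\Delta_j\to\ZZ$, because
\[
\rho(uu')\tau-\tau=\rho(u)(\rho(u')\tau-\tau)+(\rho(u)\tau-\tau).
\]
The values of coordinate $j+1$ compatible with the first $j$ coordinates therefore form a coset of $\phi(\Delta_j)$. With Euclid's algorithm we move $\tau$ to the least nonnegative value, or leave it if $\phi=0$.

Now $\Delta_{j+1}=\ker\phi$. Let $e$ generate the group of integers with $e\phi(u_k)\in\sum_{i>k}\ZZ\phi(u_i)$, and multiply $u_k^e$ by powers of the later $u_i$ to obtain an element of $\ker\phi$. Doing so for each $k$ gives a Mal'cev sequence of $\Delta_{j+1}$. There are $M=O(1)$ steps, each taking polynomial time.
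\end{proof}

A basis $b$ of a frame of type $I$ is \emph{normal} if $t_b$ is canonical for $U_I(\ZZ)$. We then call $(I,t_b,t_b^*)$ the \emph{key} of the frame. The group $\Gamma$ acts on frames by left multiplication, and two frames are equivalent exactly when their keys agree.

\begin{lemma}\label{height}
The key of an active frame has $s^{O(1)}$ bits.
\end{lemma}

\begin{proof}
Let $y=n^Tan\in\Sg$, let $\alpha_k$ be the diagonal entries of $\rho(a)$, and let $\xi\in\ZZ^M$. From $y=n^T(ana^{-1})a$, $|\xi_k|\le\xi_k^2$ and $a^{1/2}n=(a^{1/2}na^{-1/2})a^{1/2}$ we get
\begin{equation}\label{trick}
|\rho(y)\xi|\ll\sum_k\alpha_k|\xi_k|\le\sum_k\alpha_k\xi_k^2\ll\xi^T\rho(y)\xi .
\end{equation}

Let $E$ and $E^*$ be the subspaces of $\RR^M$ killed by $d\rho(\g)$ and by $d\rho(\g)^T$. Both have integral bases with $s^{O(1)}$ bits, and $E^*=\rho(x_0)E$. For $x\in X$ we have $x_0^{-1}x\in G^0$, so $\rho(x)$ agrees with $\rho(x_0)$ on $E$.

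Choose $x\in X$ and a basis $b$ of the frame with $y=x[b]\in\Sg$. For $w\in E\cap\ZZ^M$, apply \eqref{trick} to $\xi=\rho(b)^{-1}w$. This gives
\[
|\rho(b)^T\rho(x_0)w|\ll w^T\rho(x_0)w .
\]
Hence $\rho(b)^T$ has norm at most $\exp(s^{O(1)})$ on $E^*$. The same argument for the dual of $\rho$ bounds $\rho(b)^{-1}$ on $E$.

As $t\in E$, the integral vector $t_b$ has $s^{O(1)}$ bits. Expand $t^*$ in a $\QQ$-basis of the number field containing the entries of $x_0$. Its components are rational vectors in $E^*$, and $\rho(b)^T$ preserves their denominators. So $t_b^*$ has $s^{O(1)}$ bits as well. By Lemma \ref{unip}, $bu$ is normal for some $u\in U_I(\ZZ)$ with $s^{O(1)}$ bits, and \eqref{local} concludes the proof.
\end{proof}

\section{A $CW$-complex}

\begin{defn}
A \emph{vertex} is a pair $(\sigma,C)$, where $\sigma$ is a frame and $C$ is a connected component of $D_\sigma\cap X$. The $2$-complex $\KK$ has an edge for each ordered pair, and a triangle for each ordered triple, of vertices whose components have a common point and whose types increase weakly. Repeated vertices are allowed. The \emph{label} of $(\sigma,C)$ consists of the key of $\sigma$ and the set $C[b]$, where $b$ is a normal basis of $\sigma$.
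\end{defn}

The group $\Gamma$ acts on $\KK$ without inverting edges.

\begin{lemma}\label{complex}
The complex $\KK$ is simply connected. Labels are well defined and classify the $\Gamma$-orbits of vertices. A vertex of type $I$ with normal basis $b$ has stabilizer $b\Delta b^{-1}$, where $\Delta$ is the stabilizer of $t_b$ in $U_I(\ZZ)$. It is the origin of $O(1)$ edges. These are fixed by $b\Delta b^{-1}$ and end in frames $(bl,J)$ with $l\in\Sigma_I$ and $J\supset I$.
\end{lemma}

\begin{proof}
The components $C$ are connected open sets covering the simply connected manifold $X$, so their nerve is simply connected. By Lemma \ref{frames}(3), every simplex of the nerve can be ordered by increasing type. The triangles $(\nu,\nu,\nu)$ kill the loops $(\nu,\nu)$, and the triangles $(\nu,\nu',\nu)$ make opposite edges inverse to each other. So $\KK$ has the same edge-path group as the nerve.

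The normal bases of $\sigma$ form the coset $b\Delta$, and the stabilizer of $\sigma$ in $\Gamma$ is $b\Delta b^{-1}$. The stabilizer of $t_b$ in $U_I(\RR)$ is connected, being a real unipotent algebraic group. It preserves $X[b]\cap O_I$, and hence each component of this set. This proves the assertions on labels and vertex stabilizers.

By Lemma \ref{frames}(1) and (2), an edge from our vertex ends in a frame $(bl,J)$ as stated. Such a frame is fixed by $bU_I(\ZZ)b^{-1}$. It has $O(1)$ components by (RA), and we have just seen that an element of $\Gamma$ fixing a frame fixes its components.
\end{proof}

To count the orbits, put
\[
X(T)=\{x\in X\mid |w|_x\ge e^{-T}\text{ for all }0\ne w\in\g_\ZZ\}.
\]
Let $\cov(T)$ be the least number of $\Gamma$-orbits of unit balls of $X$ that cover $X(T)$. Put $p=N^2+1$ and $T_0=8p$.

\begin{lemma}\label{thick}
For $x\in X(T_0)$, the image of $X\cap B(x,1/2)$ in $\Gamma\backslash X$ has volume $\gg1$. Hence $\cov(T_0)\ll V$.
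\end{lemma}

\begin{proof}
Suppose that $1\ne\gamma\in\Gamma$ and $|\gamma-1|_x<1/2$. The powers of the integral matrix $\gamma-1$ tend to $0$, so it is nilpotent. Then $N!\log\gamma$ is a nonzero element of $\g_\ZZ$ of norm at most $2N!\,|\gamma-1|_x$. Thus $|\gamma-1|_x\gg1$ for all $\gamma\neq1$.

The elements with $d(x,\gamma\cdot x)\le1$ satisfy $|\gamma^{\pm1}|_x\ll1$. By the above they are uniformly separated for $|\cdot|_x$, so there are $O(1)$ of them. The ball therefore maps $O(1)$-to-one to the quotient. Its volume is at least that of a Euclidean ball, by nonpositive curvature. For the last assertion, take a maximal set of points of $\Gamma\backslash X(T_0)$ at mutual distances greater than $1$.
\end{proof}

Call a nonzero rational subspace $W\subset\g$ \emph{nilpotent} if all sufficiently long matrix products of its elements vanish.

\begin{lemma}\label{flow}
There are a constant $\alpha\in(0,1]$ and, for each nilpotent $W$, a flow $\varphi_W^r$ on $X$ along unit speed geodesics, such that:
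\begin{enumerate}
\item $\gamma\cdot\varphi_W^r(x)=\varphi^r_{\gamma W\gamma^{-1}}(\gamma\cdot x)$ for $\gamma\in\Gamma$;
\item $\varphi_W^r$ does not increase distances for $r\ge0$;
\item $|w|_y\ge e^{\alpha r}|w|_x$ for $w\in W$, $r\ge0$ and $y=\varphi_W^{-r}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $W$ generates the Lie algebra of a unipotent $\QQ$-subgroup of $\GG^0$. Borel and Tits \cite[\S3]{BT} attach to such a subgroup a parabolic $\QQ$-subgroup whose unipotent radical contains it, compatibly with all automorphisms of $\GG^0$. Let $Q$ be its group of real points, $\mathfrak q$ the Lie algebra, and $\mathfrak n\supset W$ the Lie algebra of the unipotent radical.

For $x\in X$, let $\mathfrak l_x$ be the Levi subalgebra of $\mathfrak q$ stable under taking adjoints with respect to $x$. Let $H_x\in[\g,\g]$ be the central element of $\mathfrak l_x$ on which the simple roots outside $\mathfrak l_x$ take the value $1$. It is self-adjoint for $x$, and $\operatorname{ad}H_x$ has positive integer eigenvalues on $\mathfrak n$. The number $\tr H_x^2$ does not depend on $x$. It is $O(1)$, because $\mathfrak{gl}_N(\mathbb C)$ has only finitely many conjugacy classes of semisimple subalgebras.

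Rescale $H_x$ so that $\varphi_W^r(x)=\exp(rH_x)\cdot x$ has unit speed. The eigenvalues on $\mathfrak n$ are then at least a constant $\alpha>0$. The eigenspaces are orthogonal, so \eqref{norm} gives (3). The construction is canonical, which gives (1). It also gives $H_{g\cdot x}=gH_xg^{-1}$ for $g\in Q$, so $\varphi_W$ is a flow.

Finally, $Q$ is transitive on $X$. For $g\in Q$, the function
\[
d(\varphi_W^r(g\cdot x),\varphi_W^r(x))=d\big(\exp(-rH_x)\,g\exp(rH_x)\cdot x,\ x\big)
\]
is convex in $r$ and bounded as $r\to+\infty$. It is therefore nonincreasing, which is (2).
\end{proof}

\begin{theorem}\label{covering}
For $T\ge T_0$ we have $\cov(T)\le V\,T^{O(1)}$, and every point of $X(T)$ is within distance $O(T)$ of $X(T_0)$. Moreover $V\gg1$.
\end{theorem}

\begin{proof}
Put $r=T/(8p)\ge1$ and $T'=T-\alpha r\ge T/2$. We show that $\cov(T)\le p\cov(T')$.

Let $x\in X(T)\setminus X(T')$. Divide $(-T/2,0]$ into $p$ intervals of length $4r$. One of them, say $(\lambda,\lambda+4r]$, contains no logarithm of a successive minimum of $(\g_\ZZ,|\cdot|_x)$. Let $W$ be the span of the $w\in\g_\ZZ$ with $|w|_x\le e^\lambda$. It is nonzero because $x\notin X(T')$. It is nilpotent because $e^\lambda<1$, so that long products of these integral matrices vanish. Every element of $\g_\ZZ$ outside $W$ has norm greater than $e^{\lambda+4r}$.

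Put $y=\varphi_W^{-r}(x)$. At $y$, the nonzero elements of $\g_\ZZ\cap W$ have norm at least $e^{-T+\alpha r}$, and those outside $W$ have norm at least $e^{\lambda+3r}\ge e^{-T/2}$. Hence $y\in X(T')$.

Fix centres for a cover of $X(T')$ by $\cov(T')$ orbits of unit balls. After translating $x$ by $\Gamma$, we have $d(y,z)\le1$ for one of these centres $z$. Then $d(x,z)\le2r$, so by \eqref{norm} the space $W$ is the span of
\[
\{w\in\g_\ZZ\mid |w|_z\le e^{\lambda+2r}\}.
\]
For fixed $z$ and varying $\lambda$ these spans form a chain, so there are at most $N^2$ possibilities for $W$. By Lemma \ref{flow}(2), $x=\varphi_W^r(y)$ lies in $B(\varphi_W^r(z),1)$. Adding these $N^2$ centres for each $z$ proves the inequality.

As $T'/T$ is a constant less than $1$, we reach $X(T_0)$ after $O(\log T)$ steps, having moved a total distance $O(T)$. In particular $X(T_0)$ is not empty. Lemma \ref{thick} now gives the bound on $\cov(T)$ and $V\gg1$.
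\end{proof}

\begin{corollary}\label{count}
The group $\Gamma$ has at most $Vs^{O(1)}$ orbits on the vertices of $\KK$. The component of every vertex meets $X(T)$, for some $T=s^{O(1)}$.
\end{corollary}

\begin{proof}
Let $(\sigma,C)$ be a vertex with normal basis $b$. By Lemma \ref{height}, \eqref{local} and (RA), the set $C[b]$ contains an algebraic point $x[b]$ of bounded degree with $s^{O(1)}$ bits. Hence $d(x[b],1)\le T=s^{O(1)}$. For $0\ne w\in\g_\ZZ$ we get $|w|_x=|b^{-1}wb|_{x[b]}\ge e^{-T}$, so $x\in X(T)$. A unit ball meets the components of $O(1)$ vertices, by Lemma \ref{frames}(4) and (RA). Now apply Theorem \ref{covering}.
\end{proof}

\section{Bass--Serre theory}\label{BS}

We first list the keys of all active frames. For comparable types $I,J$ put
\[
O_{J,I}=\{y\in\PP\mid y[u]\in O_J\text{ for some }u\in U_I(\ZZ)\}.
\]
If $J\supset I$, this is $O_J$. If $J\subset I$, size reduction shows that it is the set of forms of type $J$ with $|n_{ij}|<1$ for $i<j$ in the same block of $I$. In both cases it is tame. The search goes as follows.

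\begin{enumerate}
\item By Lemma \ref{frames}(5), compute a frame $\sigma_0$ whose domain contains $B(x_0,\delta/2)$, and a normal basis $b_0$ of it. Enter its key in a dictionary.
\item Take an untreated key $(I,t_b,t_b^*)$. For each $l\in\Sigma_I$, each $J$ comparable with $I$, and each component of $X[bl]\cap O_{J,I}$, compute a point $y$ of that component and $u\in U_I(\ZZ)$ with $y[u]\in O_J$. Enter the key of $(blu,J)$ if it is new.
\item Repeat step 2 until all keys have been treated.
\end{enumerate}

By \eqref{local}, step 2 uses only the key and not the matrix $b$.

\begin{lemma}\label{search}
The search finds exactly the keys of the active frames, in time $Vs^{O(1)}$.
\end{lemma}

\begin{proof}
Every frame produced is active. By Corollary \ref{count}, step 2 is carried out at most $Vs^{O(1)}$ times. Its input always has $s^{O(1)}$ bits by Lemma \ref{height}, so it takes time $s^{O(1)}$. This includes the dictionary operations, if the keys are stored in a prefix tree.

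Say that a frame is \emph{found} if its key is in the final dictionary. As $X$ is connected, it suffices to prove the following: if $\sigma=(b,I)$ is found, with $b$ normal, and $x\in X\cap D_\sigma\cap D_{\sigma'}$, then $\sigma'$ is found. By Lemma \ref{frames} we have $\sigma'=(blu',J)$ with $l\in\Sigma_I$, $u'\in U_I(\ZZ)$ and $J$ comparable with $I$.

If $J\supset I$, then $\sigma'=(bl,J)$, and step 2 produces it.

Suppose that $J\subsetneq I$, and let $Y$ be the component of $X[bl]\cap O_{J,I}$ containing $x[bl]$. The connected subset $Y[(bl)^{-1}]$ of $X$ is covered by the domains of the frames $(blu,J)$, $u\in U_I(\ZZ)$. Those whose domains meet it include $\sigma'$ and a frame produced in step 2. These two are joined by a chain of frames of type $J$ in which consecutive domains meet in $X$. The previous case, applied along the chain, shows that $\sigma'$ is found.
\end{proof}

Next we compute the quotient graph of $\KK$.

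\begin{enumerate}
\setcounter{enumi}{3}
\item For each key compute the components of $X[b]\cap O_I$. This gives all labels $v$. Compute a Mal'cev sequence of the group $\Delta_v$ of Lemma \ref{complex}.
\item For each label $v$, with normal basis $b$, run through the distinct active frames $(bl,J)$ with $l\in\Sigma_I$ and $J\supset I$, and through their components that meet the component of $v$. This lists the edges $e:v\to v'$. For each, compute a matrix $c_e$ such that $bc_e$ is a normal basis of the terminus.
\item Choose a spanning tree of the resulting graph, ignoring orientations. Take as root the label $v_0$ of the vertex $(\sigma_0,C_0)$ with $x_0\in C_0$. Define bases $b_v$ by $b_{v_0}=b_0$ and $b_{v'}=b_vc_e$ for the edges $e:v\to v'$ of the tree. These products are not multiplied out.
\end{enumerate}

\begin{lemma}\label{pres}
The group $\Gamma$ is generated by the groups $\Delta_v$ and one letter $g_e$ for each edge, subject to the following relations:
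\begin{itemize}
\item[0.] the relations of the groups $\Delta_v$;
\item[1.] $g_e=1$ if $e$ lies in the tree;
\item[2.] $g_e^{-1}\cdot u\cdot g_e=c_e^{-1}uc_e\in\Delta_{v'}$, for $e:v\to v'$ and $u$ in the Mal'cev sequence of $\Delta_v$;
\item[3.] $g_e\cdot g_f=g_h\cdot u$, for all $e:v\to v'$, $f:v'\to v''$ and $h:v\to v''$ such that $u=c_h^{-1}c_ec_f$ lies in $\Delta_{v''}$.
\end{itemize}
Here $u\in\Delta_v$ stands for $b_vub_v^{-1}$, and $g_e$ stands for $b_vc_eb_{v'}^{-1}$.
\end{lemma}

\begin{proof}
We use Brown's theorem \cite[Theorem 1]{Bro}, as in \cite[Theorem 4.1]{BCNS}. For an action without inversions on a simply connected complex, it says that the group is the fundamental group of the quotient graph of groups, modulo one relation for each orbit of $2$-cells, read along the boundary.

The bases $b_v$ determine a tree of representatives in $\KK$. By Lemma \ref{complex}, the edges starting in this tree represent the orbits of edges exactly once, and each has the same stabilizer as its origin. The element $g_e$ carries the representative of $v'$ to the terminus of $e$. So relations 0--2 present the fundamental group of the graph of groups.

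Consider a triangle starting at the representative of $v$, with sides in the orbits $e,f,h$. Both $b_vc_ec_f$ and $b_vc_h$ are normal bases of its last vertex. Hence $c_h^{-1}c_ec_f\in\Delta_{v''}$, and its boundary relation occurs in 3. All relations in 3 hold in $\Gamma$, so including any others does no harm.
\end{proof}

\begin{theorem}\label{main}
There is a deterministic algorithm which, given $t$, computes a presentation of $\Gamma$ in time $Vs^{O(1)}$. Each relator is a product of $O(1)$ powers of generators, with exponents of $s^{O(1)}$ bits. The generators are given by one straight-line program of length $Vs^{O(1)}$ on matrices in $\GL_N(\ZZ)$ with $s^{O(1)}$ bits.
\end{theorem}

\begin{proof}
Run steps 1--6. By Lemma \ref{complex}, each label is the origin of $O(1)$ edges, and so contributes $O(1)$ generators and relations to Lemma \ref{pres}. They are computed in time $s^{O(1)}$, by (RA) and Lemmas \ref{unip} and \ref{height}. Lemma \ref{search} and Corollary \ref{count} give the total time. Step 6 and the last sentence of Lemma \ref{pres} give the straight-line program.
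\end{proof}

\begin{rem}
Adding generators for repeated squares turns this into a presentation of total length $Vs^{O(1)}$ in the ordinary sense.
\end{rem}

\section{Solving the word problem}

We keep the tables computed in Section \ref{BS}.

\begin{theorem}\label{word}
A matrix $\gamma\in\Gamma$ with $s'$ bits can be written as a product of powers of the generators of Theorem \ref{main}, with exponents in binary, in deterministic time $(s+s')^{O(1)}$.
\end{theorem}

\begin{proof}
The geodesic from $x_0$ to $\gamma\cdot x_0$ lies in $X$ and has length $(s+s')^{O(1)}$. Divide it by equally spaced points $p_0,\dots,p_k$ into polynomially many pieces of length at most $\delta/8$. By (RA), compute a real matrix $h$ with $x_0=h^Th$ and $\gamma\cdot x_0=h^T\diag(\lambda_i)h$. Then $p_j=h^T\diag(\lambda_i^{j/k})h$ can be approximated to polynomially many digits in polynomial time.

Fix a rational $\eta>0$ so small that the sets
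\begin{equation}\label{box}
B_z=\{y\in\PP\mid(1+\eta)^{-1}z<y<(1+\eta)z\}
\end{equation}
have diameter at most $\delta/8$. For $0<j<k$ compute a rational $z_j$ with $p_j\in B_{z_j}$, a point $y_j\in X\cap B_{z_j}$ by (RA), and a frame $\sigma_j$ whose domain contains $B(z_j,\delta)$. Put $y_0=x_0$, $y_k=\gamma\cdot x_0$ and $\sigma_k=\gamma\sigma_0$.

The component $C_j$ of $D_{\sigma_j}\cap X$ containing $y_j$ contains the convex set $X\cap B(y_j,\delta/2)$, and hence $y_{j+1}$. So consecutive vertices $(\sigma_j,C_j)$ are joined by an edge of $\KK$, in one direction or the other. Compute their labels $v_j$ and normal bases $\beta_j$, taking $\beta_0=b_0$ and $\beta_k=\gamma b_0$. Note that $v_k=v_0$. With $d_j=\beta_{j-1}^{-1}\beta_j$ we have
\[
\gamma=\prod_{j=1}^k b_{v_{j-1}}\,d_j\,b_{v_j}^{-1}.
\]

If the $j$th edge points forwards, then $d_j=c_eu$ for one of the $O(1)$ edges $e:v_{j-1}\to v_j$ in the table and some $u\in\Delta_{v_j}$. The $j$th factor is then $g_e\cdot u$, and we write $u$ in the Mal'cev sequence. If the edge points backwards, treat $d_j^{-1}$ in the same way and invert. The matrices $b_v$ are never evaluated, and every step takes polynomial time.
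\end{proof}

The same tables solve the equivalence problem.

\begin{corollary}
Given $t'\in\ZZ^M$ with $s'$ bits, one can decide in time $(s+s')^{O(1)}$ whether $t'$ is $\GL_N(\ZZ)$-equivalent to $t$.
\end{corollary}

\begin{proof}
By (RA), find $h\in\GL_N(\RR)$ with $\rho(h)^{-1}t=t'$. If there is none, the answer is no. Compute a frame $(b,I)$ whose domain contains $x_0[h]$. If $t'=t_g$ with $g\in\GL_N(\ZZ)$, then $hg^{-1}\in G$, so $x_0[h]\in X[g]$ and $(gb,I)$ is active. The canonical element of the $U_I(\ZZ)$-orbit of $\rho(b)^{-1}t'$ then occurs in a key of type $I$. Conversely, if it occurs, then $t'$ is equivalent to $t$.
\end{proof}

\section{Examples}

\subsection{Units of orders}

Let $\Lambda$ be any order in a semisimple $\QQ$-algebra $A$ of dimension $N$, given by a multiplication table. Let $t$ be the tuple of right multiplications by the basis elements, on which $\GL_N$ acts by conjugation. Its stabilizer consists of the invertible left multiplications, so $\Gamma=\Lambda^\times$. After applying Remark \ref{char}, $X$ is the space of positive elements of $A_\RR$ with norm one in each simple factor of $A$. For simple $A$ this is the cone of \cite{BCNS} modulo homotheties.

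For instance, a maximal order of discriminant $D$ in an indefinite quaternion algebra over $\QQ$ has $V\ll D$. From a table with $O(\log D)$ bits we obtain a presentation in time $D(\log D)^{O(1)}$.

\subsection{Semisimple groups}

There are finitely many conjugacy classes of connected semisimple subgroups of $\GL_N(\mathbb C)$. Hence there is one tensor representation $\rho_0$, depending only on $N$, in which each such group is the pointwise stabilizer of its fixed vectors. A basis of these vectors is computed from the Lie algebra by linear algebra. Taking for $\rho$ a sum of $\dim\rho_0$ copies of $\rho_0$, we see that Theorems \ref{main} and \ref{word} hold for every connected semisimple $\QQ$-subgroup of $\GL_N$ given by its Lie algebra, with constants depending only on $N$.

\subsection{Lower bounds}

Let $\ell$ be a prime, and let $\Lambda\subset\ZZ^{2\times2}$ be the order of matrices that are upper triangular modulo $\ell$. Then $s=O(\log\ell)$ and $V\asymp\ell$. The group $\Lambda^\times$ contains $\Gamma_0(\ell)$ with index $2$, and $\Gamma_0(\ell)$ maps onto $\ZZ^{2g}$, where $g\ge(\ell-13)/12$ is the genus of $X_0(\ell)$. So $\Lambda^\times$ needs $\gg V$ generators. No algorithm can therefore write down a presentation in time $V^{1-\varepsilon}s^{O(1)}$ for all inputs.

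The binary exponents in Theorem \ref{word} are also necessary. In the virtually free group $\GL_2(\ZZ)$, the word length of $\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$ grows linearly in $m$.

\subsection{Compact manifolds}

Nerves of covers by small convex sets are used in \cite{Gel,LP}. With the dictionary of keys, such a nerve can be computed without comparing all pairs of sets.

\begin{theorem}\label{compact}
If $\Gamma$ is torsion-free and $\Gamma\backslash X$ is compact, then a simplicial complex with $O(V)$ simplices, homotopy equivalent to $\Gamma\backslash X$, can be computed in time $Vs^{O(1)}$.
\end{theorem}

\begin{proof}
By Godement's criterion, $\Gamma$ has no unipotent element other than $1$. So all $\Delta_v$ are trivial and normal bases are unique. If $d(x,\gamma\cdot x)$ is less than a suitable constant $\varepsilon\in(0,1)$, the eigenvalues of $\gamma$ have modulus so close to $1$ that they are roots of unity, by Kronecker's theorem in bounded degree. Then a power of $\gamma$ is unipotent, and $\gamma=1$.

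Choose $\eta$ so that the sets $B_z$ of \eqref{box} have diameter less than $\varepsilon/10$. They are geodesically convex, because $y\mapsto\xi^Ty^{\pm1}\xi$ is convex along geodesics. For a large fixed integer $m$, let $\mathcal Z$ be the set of forms $(na)^T(na)$, where $a$ is diagonal with entries in $(1+1/m)^\ZZ$ and $n$ is upper unitriangular with $n_{ij}\in m^{i-j}\ZZ$. Every upper triangular $g$ with positive diagonal is $g'na$ with $g'$ close to $1$, so the $B_z$ with $z\in\mathcal Z$ cover $\PP$. Conversely, if $nag^{-1}$ is bounded, there are $O(1)$ choices for $a$, and then successively for each entry of $n$. So a unit ball contains $O(1)$ points of $\mathcal Z$, and $O(1)$ candidates for them can be listed in polynomial time.

For each vertex $(\sigma,C)$, with normal basis $b$, take the sets $X\cap B_z[b^{-1}]$ for those $z\in\mathcal Z$ for which $B_z$ meets $C[b]$. They form a $\Gamma$-invariant cover of $X$ by small convex open sets. By Lemma \ref{frames}(4), a ball of radius $1/2$ meets $O(1)$ of them. The injectivity radius is at least $\varepsilon/2$, so $O(V)$ such balls cover $\Gamma\backslash X$. The images of our sets therefore form a good cover of $\Gamma\backslash X$, whose nerve has $O(V)$ simplices and the required homotopy type.

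It remains to compute the nerve. Each $C$ is relatively compact, since its translates are locally finite, its vertex has trivial stabilizer and $\Gamma$ is cocompact. The supremum of $\tr y+\tr y^{-1}$ on $C[b]$ is defined by a tame condition. Hence $C[b]$ lies within distance $s^{O(1)}$ of $1$, and the relevant $z$ have $s^{O(1)}$ bits. As $C[b]$ is connected, we find them all by starting at a sample point and passing repeatedly to neighbouring $z$. For each $z$, Lemma \ref{frames}(4) gives the nearby frames. We look up their keys, list the nearby points of $\mathcal Z$ in their normal bases, and test the $O(1)$ possible intersections by (RA). This takes time $s^{O(1)}$ for each set.
\end{proof}

\section{Implementation}

The generators in Theorem \ref{main} are left as products because their entries may be very long, as happens for real quadratic fields. When $X$ has no Euclidean factor they can be multiplied out. We use a spectral gap to bound their size, as Li and Margulis did for orthogonal groups \cite{LM}.

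\begin{lemma}
If the centre of $G^0$ is compact, the generators can be written out as matrices in total time $V(s+\log(2+V))^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume that $X$ is not a point. The group $\Gamma$ contains the image of a product of congruence subgroups of the $\QQ$-simple factors of the simply connected cover of the derived group. Property $(\tau)$ gives a spectral gap for the congruence quotients of each noncompact factor, depending only on its real form (\cite{Clo}, \cite[Theorem 4.1]{EMMV}). Only finitely many real forms and metrics occur. So the Laplacian of $\Gamma\backslash X$ has a spectral gap $\lambda_1\gg1$.

Let $Y\subset\Gamma\backslash X$ be closed, and suppose that its $1$-neighbourhood $Y'$ has volume at most $V/2$. The Poincar\'e inequality for $\max(0,1-d(\cdot,Y))$ gives $\vol Y'\ge(1+\lambda_1/2)\vol Y$. With Lemma \ref{thick}, it follows that any two points of $\Gamma\backslash X(T_0)$ are at distance $O(\log(2+V))$.

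By Corollary \ref{count} and Theorem \ref{covering}, the component of every vertex comes within $s^{O(1)}$ of $X(T_0)$. By Lemma \ref{frames}(5), a geodesic of length $L$ gives a path of $O(1+L)$ edges in $\KK$. A breadth-first tree in step 6 therefore has depth $(s+\log(2+V))^{O(1)}$. Each $b_v$ is a product of that many matrices with $s^{O(1)}$ bits.
\end{proof}

The algorithms have not been implemented, and the constants coming from $\Sigma_I$ and (RA) are large. All bounds are for fixed $N$ and $\rho$. In particular, we prove no uniformity when the degree of the centre of $A$ grows.

\end{document}
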